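\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\OSp}{OSp}
\DeclareMathOperator{\SOSp}{SOSp}
\DeclareMathOperator{\IC}{IC}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
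\newtheorem{rem}[defi]{Remark}
\newtheorem{ex}[defi]{Example}
\theoremstyle{plain}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{thm}[defi]{Theorem}

\begin{document}
\title{The Yoneda algebra of the orthosymplectic supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all extension groups between finite dimensional irreducible representations of $\SOSp(r|2n)$, together with their products. For a block of atypicality $k$, the Yoneda algebra is Morita equivalent to an explicit algebra of operators on polynomials in $k$ variables, or to a skew group algebra obtained from it. This algebra is a type C analogue of Webster's tensor product algebras. The proof is a Springer theory for supergroups, with $\GL(1|1)^k$ in place of the maximal torus.
\end{abstract}

\maketitle

\section{Introduction}

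\subsection*{Yoneda algebras}
The Yoneda algebra of an abelian category $\cB$ is
\[
E(\cB)=\bigoplus_{S,S'}\Ext^*_{\cB}(S,S'),
\]
where $S$ and $S'$ run through the irreducible objects. If $\cB$ is Koszul, this is the Koszul dual and it determines $\cB$, see \cite{BGS,MOS}. To make use of the duality, one has to know which algebra it is.

Heidersdorf, Nehme and Stroppel \cite{HNS} proved a Koszulity criterion for semi-infinite highest weight categories and applied it to the infinite Khovanov algebras of type B. A main reason to study these algebras is the theorem of Ehrig and Stroppel \cite{ES17,ES21} that certain subquotients of them describe the blocks of $\OSp(r|2n)$. These blocks are in general not highest weight categories, so the criterion does not apply to them, and there are no standard modules from which to compute extensions.

This is in contrast with type A. The blocks of $\GL(m|n)$ are Koszul highest weight categories described by Khovanov algebras \cite{BS}, and Webster \cite{Web16} identified the Koszul duals of the finite Khovanov algebras with his tensor product algebras. In the orthosymplectic case, the blocks of atypicality one \cite{Ger,GS}, the cohomology ring \cite{BKN} and the first extension groups \cite{Gor} have been studied in detail. We know of no published description of the Yoneda algebra in atypicality at least two.

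\subsection*{The main result}
Fix $k\geq1$ and let $R=\C[x_1,\dots,x_k]$ with $\deg x_i=2$. The group $W$ of signed permutations acts on $R$ and on $\Z^k$. Its simple reflections are $s_i=(i,i+1)$ for $i<k$ and the sign change $s_k$ of the last coordinate. The Demazure operators are
\[
\partial_i=\frac{1}{x_i-x_{i+1}}(1-s_i)\quad(i<k),\qquad \partial_k=\frac1{2x_k}(1-s_k).
\]
Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$, put $|a|=\sum_i|a_i|$, and set
\[
\Lambda=\{a\in\Z^k\mid a_1\geq\dots\geq a_k\geq0\},\qquad \Lambda^+=\{a\in\Lambda\mid a_k\geq1\}.
\]
For $a\in\Lambda$, let $R_a$ be a copy of $R$ with $1$ placed in degree $|a|$.

\begin{defi}\label{def:T}
The algebra $\T=\bigoplus_{a,b\in\Lambda}\T_{b,a}$ is the subalgebra of $\bigoplus_{a,b}\Hom_\C(R_a,R_b)$ generated by
\begin{enumerate}
\item the identity $1_a$ and the multiplications by $x_i$ on each $R_a$,
\item the maps $u_i^+\colon R_a\to R_{a+e_i}$, $f\mapsto f$, and $u_i^-\colon R_{a+e_i}\to R_a$, $f\mapsto x_if$, whenever $a$ and $a+e_i$ lie in $\Lambda$,
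\item the maps $\partial_i\colon R_a\to R_a$, whenever $s_ia=a$.
\end{enumerate}
It is graded with $\deg u_i^\pm=1$ and $\deg\partial_i=-2$. We put $\T^+=\bigoplus_{a,b\in\Lambda^+}\T_{b,a}$.
\end{defi}

By \cite[Theorem 2]{GS}, a block of atypicality $k$ of finite dimensional representations of $\SOSp(r|2n)$ is equivalent to the principal block of $\SOSp(2k+t|2k)$. Here $t=1$ if $r$ is odd, and $t\in\{0,2\}$ if $r$ is even. We say that the block has \emph{type $t$}.

\begin{thm}\label{thm:intro}
Let $\cB$ be a block of $\SOSp(r|2n)$ of atypicality $k\geq1$.
\begin{enumerate}
\item If $\cB$ has type $1$ or $2$, then $E(\cB)$ is graded Morita equivalent to $\T$. The same holds for the principal block of $\OSp(2k|2k)$.
\item If $\cB$ has type $0$, then $E(\cB)$ is graded Morita equivalent to $\T^+\rtimes\Z/2$, for the involution given in Section \ref{sec:all}.
\end{enumerate}
\end{thm}

The Morita equivalence is explicit. We induce the characters $\Ber^{-a_1}\boxtimes\dots\boxtimes\Ber^{-a_k}$ of $\GL(1|1)^k$ through a parabolic subgroup and obtain complexes $X_a$. We show that these are direct sums of shifted irreducibles, that every irreducible in the principal block occurs, and that $\Ext^*(X_a,X_b)=\T_{b,a}$. The proof does not use Khovanov algebras.

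The complex $X_0$ has been studied before. Grantcharov, Grantcharov, Nakano and Wu \cite{GGNW} related its cohomology to the Poincar\'e polynomial of a reflection group, building on the detecting subalgebras of \cite{BKN}. Sam and Snowden \cite{SS} treated super Grassmannians. Our main new ingredient is a Mackey formula for all the $X_a$, see Proposition \ref{prop:mackey}.

\subsection*{Applications}
The space $\T_{b,a}$ has an explicit basis and graded dimension
\begin{equation}\label{eq:h}
h_{b,a}(q)=\frac1{(1-q^2)^k}\sum_{w\in W}q^{|b-wa|-2\ell(w)} .
\end{equation}
The dimension of every extension group between irreducibles in the principal blocks follows from \eqref{eq:h} by a finite recursion, see Corollary \ref{cor:dim}.

As a second application, we combine Theorem \ref{thm:intro} with the grading of Ehrig and Stroppel. This makes Koszul duality explicit.

\begin{thm}\label{thm:koszul}
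Let $\cB$ be the principal block of $\OSp(2k+t|2k)$ with $t\in\{0,1,2\}$. Then $\cB$ is Koszul, and its Koszul dual is graded Morita equivalent to $\T$. The category $D^b(\cB)$ is equivalent to the category of perfect dg modules over $\T$ with zero differential. Up to equivalence, $\cB$ does not depend on $t$.
\end{thm}

Koszulity is \cite[Conjecture D]{ES17}, and the independence of $t$ is expected in the introduction of that paper.

\subsection*{Outlook}
The periplectic supergroup $\mathrm P(2k)$ also has a Levi subgroup $\GL(1|1)^k$. Its representation category is not Koszul \cite{Neh}. Since the proof of Theorem \ref{thm:intro} does not rely on Koszulity, the complexes $X_a$ may be useful there as well.

\section{The algebra $\T$}\label{sec:T}

In this section we construct a basis of $\T$ and describe its indecomposable projective modules. The method is the usual one for convolution algebras of Steinberg varieties, see \cite{VV,Sau}. Bases indexed by paths through chambers appear in \cite{Web}.

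We write $\dim_q$ for graded dimensions and $K$ for the fraction field of $R$. If $a\in\Lambda$ has $a_k=1$, then the operator $s_k=2u_k^+\partial_ku_k^--1$ belongs to $\T_{a,a}$.

\begin{lem}\label{lem:morita}
The idempotents $1_a$ with $a\in\Lambda^+$ generate $\T$ as an ideal. Hence $\T^+$ is graded Morita equivalent to $\T$.
\end{lem}

\begin{proof}
Let $a\in\Lambda\setminus\Lambda^+$, and let $j$ be minimal with $a_j=0$. The ideal generated by $1_{a+e_j}$ contains $u_j^-u_j^+=x_j1_a$. The reflections $s_j,\dots,s_{k-1}$ lie in $\T_{a,a}$, so this ideal contains $x_k1_a$. It therefore contains $(\partial_kx_k+x_k\partial_k)1_a=1_a$. Now use induction on the number of zero entries of $a$.
\end{proof}

For $w\in W$, let $n(w)$ be the number of sign changes in $w$.

\begin{lem}\label{lem:tau}
For $a,b\in\Lambda$ and $w\in W$ there is a product of generators $\tau_w\in\T_{b,a}$ of degree $|b-wa|-2\ell(w)$ with
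\[
\tau_w\in K^\times w+\sum_{\ell(v)<\ell(w)}Kv .
\]
It passes only through weights whose entries are at most $\max(a_1,b_1)$. If $a,b\in\Lambda^+$, one can also choose $\tau_w$ as a product of operators $u_i^\pm$, $\partial_i$ with $i<k$, and $s_k$, all between weights in $\Lambda^+$.
\end{lem}

\begin{proof}
Choose generic points $p,p'$ in the chamber $\{v_1>\dots>v_k>0\}\subset\mathbb R^k$ whose nearest lattice points are $a$ and $b$. The segment from $wp$ to $p'$ crosses $\ell(w)$ reflection hyperplanes and $|b-wa|$ hyperplanes of the form $v_i\in\frac12+\Z$, one at a time.

Fold the segment into the closed chamber by means of $W$, and follow the nearest lattice point. It starts at $a$, stays in $\Lambda$ and ends at $b$. When it moves by $\pm e_i$, apply $u_i^\pm$. When the path hits the wall of $s_i$, the nearest lattice point is fixed by $s_i$, and we apply $\partial_i$. The walls which are hit form a reduced expression of $w$. So the product has the stated degree and leading term. The bound on the entries holds because cubes are convex.

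For the last statement, round all coordinates up instead. Use the hyperplanes $v_i\in\Z\setminus\{0\}$, and apply $s_k$ at the wall $v_k=0$. The product then has $|b-wa|-2n(w)$ factors $u_i^\pm$ and $\ell(w)-n(w)$ factors $\partial_i$, so its degree is the same.
\end{proof}

For either choice the $\tau_w$ are linearly independent over $R$, and $\dim_q\bigoplus_wR\tau_w=h_{b,a}$.

Fix $m\geq1$. For $a\in\Lambda$ with $a_1\leq m$, let $Z_a$ be the variety of pairs $(F,v)$, where $F_1\subset\dots\subset F_k$ is a complete isotropic flag in the symplectic space $\C^{2k}$ and $v\in(\C^{2k})^m$ satisfies
\[
v_j\in F_{\#\{i\,\mid\,a_i\geq j\}}\qquad(1\leq j\leq m).
\]
This is a vector bundle of rank $|a|$ over the flag variety, which has dimension $k^2$. Let $\pi_a(F,v)=v$ and
\[
\cK_a=\pi_{a*}\C[k^2+|a|]\in D^b_{\Sp(2k)}\big((\C^{2k})^m\big).
\]

\begin{prop}\label{prop:basis}
For either choice in Lemma \ref{lem:tau}, the $\tau_w$ form a basis of the left $R$-module $\T_{b,a}$. In particular $\dim_q\T_{b,a}=h_{b,a}$. For $a_1,b_1\leq m$ there are isomorphisms $\Ext^*(\cK_a,\cK_b)\cong\T_{b,a}$ compatible with composition.
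\end{prop}

\begin{proof}
The group $\Ext^d(\cK_a,\cK_b)$ is the equivariant Borel--Moore homology of $Z_a\times_{(\C^{2k})^m}Z_b$ in degree $\dim Z_a+\dim Z_b-d$, see \cite[Section 8.6]{CG} and \cite{Sau}. Stratify this variety by the relative position $w$ of the two flags. The stratum is a vector bundle of rank $\frac12(|a|+|b|-|b-wa|)$ over an orbit of dimension $k^2+\ell(w)$ whose equivariant cohomology is $R$. It contributes a copy of $R$ generated in degree $|b-wa|-2\ell(w)$. These degrees all have the same parity, so $\dim_q\Ext^*(\cK_a,\cK_b)=h_{b,a}$.

The Thom isomorphism identifies the equivariant cohomology of the costalk of $\cK_a$ at $0$ with $R_a[k^2]$, where $x_i=c_1(F_i/F_{i-1})$. This gives maps $\Ext^*(\cK_a,\cK_b)\to\Hom(R_a,R_b)$ compatible with composition. The bundle $Z_a$ is a subbundle of $Z_{a+e_i}$ with quotient $F_i/F_{i-1}$. Its Gysin and restriction morphisms act as $u_i^+$ and $u_i^-$. If $s_ia=a$, then $\pi_a$ factors through the $\PP^1$-bundle which forgets $F_i$. Integration along the fibres followed by pullback acts as $\pm\partial_i$.

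The image therefore contains $\bigoplus_wR\tau_w$ for the first choice of the $\tau_w$. Comparing graded dimensions, the map is an isomorphism onto this space. Any given element of $\T_{b,a}$ lies in the image when $m$ is large, so $\T_{b,a}=\bigoplus_wR\tau_w$. The second choice spans a subspace of the same graded dimension and is thus a basis too.
\end{proof}

Let $\cP\subset\Lambda$ be the set of strict partitions with at most $k$ parts, padded with zeros and ordered by inclusion. For $c\in\cP$ with $l$ nonzero parts, put
\[
f_c=\prod_{i=1}^{k-l}\frac{q^{2i}-q^{-2i}}{q-q^{-1}} .
\]
A finite dimensional graded vector space is \emph{symmetric} if its graded dimension is invariant under $q\mapsto q^{-1}$.

\begin{prop}\label{prop:dec}
There are pairwise non-isomorphic irreducible perverse sheaves $\IC_c$, for $c\in\cP$ with $c_1\leq m$, such that
\[
\cK_a\cong\bigoplus_c\IC_c\otimes M_{a,c}
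\]
with all $M_{a,c}$ symmetric. For $c\in\cP$ we have $\dim_qM_{c,c}=f_c$. Moreover $\dim_qM_{c,c'}$ is divisible by $f_c$, and it is zero unless $c'\subseteq c$.
\end{prop}

\begin{proof}
Consider the group of triangular matrices which rescale each $v_j$ and add to it combinations of $v_{j+1},\dots,v_m$. Its product with $\Sp(2k)$ acts on each $Z_a$. The image of $\pi_a$ consists of tuples with isotropic span. To such a tuple attach the strict partition
\[
c=\{j\mid v_j\notin\langle v_{j+1},\dots,v_m\rangle\}.
\]
By Gaussian elimination and Witt's theorem, the tuples with given $c$ form one orbit $O_c$. Its stabilisers are connected. Indeed, a stabiliser is an extension of the group of triangular matrices preserving a coordinate subspace by the pointwise stabiliser of an isotropic subspace in $\Sp(2k)$.

The decomposition theorem \cite{BBD,BL} now gives the decomposition with $\IC_c=\IC(\overline{O}_c)$. Verdier duality shows that $M_{a,c}$ is symmetric.

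Let $c$ have $l$ nonzero parts. Forgetting $F_{l+1},\dots,F_k$ makes $Z_c$ a flag bundle whose fibre has normalised Poincar\'e polynomial $f_c$. The base of this bundle maps birationally onto $\overline O_c$, because over $O_c$ we must have $F_i=\langle v_{c_1},\dots,v_{c_i}\rangle$ for $i\leq l$. The conditions defining $Z_c$ show that $O_{c'}\subseteq\overline O_c$ implies $c'\subseteq c$. This proves the remaining statements.
\end{proof}

These properties characterise the summand $\IC_c$ of $\cK_c$, including its shift, in terms of $\T$. In particular the labelling and the $\dim_qM_{a,c}$ do not depend on $m$.

\section{The Yoneda algebra of the principal blocks}\label{sec:main}

Fix $t\in\{0,1,2\}$ and put
\[
G=\SOSp(2k+t|2k),\ \ \Lambda_t=\Lambda\quad(t=1,2),\qquad G=\OSp(2k|2k),\ \ \Lambda_0=\Lambda^+\quad(t=0).
\]
Let $V$ be the natural representation, $\lie g=\Lambda^2V$ the Lie superalgebra, $G^\circ$ the identity component and $G_{\bar0}$ the even subgroup. Let $H$ be the diagonal torus, with the usual characters $\varepsilon_i$ and $\delta_i$, and let $W_0=N_{G_{\bar0}}(H)/H$.

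As in \cite{GS}, we only consider representations in which the parity of a weight vector is the sum of the $\delta$-coefficients of its weight modulo $2$. The principal block $\cB_t$ consists of the finite dimensional representations with the generalised central character of the trivial representation. Its irreducible objects are self-dual. For $t=2$, this uses that their highest weights have $\varepsilon_{k+1}$-coefficient zero.

For $z\in\C^k$ define $\hat z\in\lie h$ by $\varepsilon_i(\hat z)=\delta_i(\hat z)=z_i$ for $i\leq k$, and $\varepsilon_{k+1}(\hat z)=0$ if $t=2$. These elements form a subspace $\lie z$. It is isotropic for the $W_0$-invariant form
\[
(h,h')=\sum_i\delta_i(h)\delta_i(h')-\sum_i\varepsilon_i(h)\varepsilon_i(h'),
\]
and its stabiliser in $W_0$ is identified with $W$. Put $\gamma(z)=(\hat z,-)=\sum_iz_i(\delta_i-\varepsilon_i)$. We call $z\in\mathbb R^k$ \emph{dominant} if $z_1\geq\dots\geq z_k\geq0$.

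Let $y=(k,\dots,2,1)$. The nonnegative eigenspaces of $\hat y$ define a parabolic subgroup $P=L\ltimes U$ of $G^\circ$ with
\[
L=\GL(1|1)^k\times\SO(t).
\]
The even part of $P$ is a Borel subgroup of $G_{\bar0}$. For $a\in\Z^k$, let $\C_a$ be the character of $P$ of weight $\gamma(a)$, and let $\cL_a$ be the associated line bundle on $G/P$. Define
\[
X_a=R\Ind_P^G\C_a=R\Gamma(G/P,\cL_a).
\]
Choose a Borel subgroup $B\subset P$ for which the $\varepsilon_i-\delta_i$ are simple roots. By \cite[Section 3]{GS}, a highest weight $\lambda$ has trivial central character exactly when $\lambda+\rho$ is conjugate to an element of $\rho+\gamma(\C^k)$ under the Weyl group of $\lie g_{\bar0}$. Hence $X_a\in D^b(\cB_t)$ by \cite[Lemma 4]{GS}.

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item For $a,b\in\Lambda_t$ there are isomorphisms $\Ext^*_G(X_a,X_b)\cong\T_{b,a}$ compatible with composition.
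\item The irreducible objects of $\cB_t$ can be labelled as $S(c)$, $c\in\cP$, in such a way that
\[
X_a[k^2]\cong\bigoplus_{c\in\cP}S(c)\otimes M_{a,c}\qquad\text{for all }a\in\Lambda_t.
\]
\end{enumerate}
\end{thm}

We first let the extension groups act on polynomials, then compute their size, and then treat the subgroups of rank one.

\subsection{The polynomial representation}\label{sec:poly}
Write $\lie l$ for the Lie superalgebra of $L$. The representations of $L$ with weights in $\gamma(\Z^k)$ form a direct summand of the category of all representations. They are the $\Z^k$-graded modules over the ordinary exterior algebra of $\lie l_{\bar1}$. Hence $\Ext^*_L(\C_a,\C_b)$ is the component of multidegree $b-a$ in
\[
\Sym(\lie l_{\bar1}^*)=\C[u_1^+,u_1^-,\dots,u_k^+,u_k^-].
\]
Here $u_i^\pm$ has cohomological degree $1$ and multidegree $\pm e_i$. We normalise so that $x_i=u_i^+u_i^-$ is the $i$-th coordinate of the map $\lie l_{\bar1}\to\lie z$, $\xi\mapsto\frac12[\xi,\xi]$. Then $H^*(L,\C)=R$, and conjugation induces the standard action of $W$.

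Suppose that $Q=L'\ltimes U'$, and that a central cocharacter of $L'$ acts with positive weights on the Lie superalgebra of $U'$. If it acts trivially on a complex $N$ of $L'$-modules, then the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:HS}
H^*(Q,N)=H^*(L',N).
\end{equation}
Put $\V=H^*(G,-)$. For $a\in\Lambda$, Frobenius reciprocity and \eqref{eq:HS} give
\[
\V(X_a)=H^*(L,\C_a)=R\cdot\prod_i(u_i^+)^{a_i}\cong R_a .
\]
We obtain degree preserving maps
\[
\Phi\colon\Ext^*_G(X_a,X_b)\longrightarrow\Hom(R_a,R_b)
\]
compatible with composition. The classes induced from $x_i$ and $u_i^\pm$ act as the operators of the same name in Definition \ref{def:T}.

\subsection{A Mackey formula}
For a finite dimensional $H$-module $N$, let $\Sigma(N)$ be the sum of its even weights minus the sum of its odd weights. This is the weight of $\Ber N$. Put $\varrho=\frac{t-1}2(1,\dots,1)$, so that $\Lambda_t$ consists of those $a$ for which $a+\varrho$ is dominant.

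Under $\lie z$, the Lie superalgebra $\lie u$ of $U$ splits into two kinds of pieces.
\begin{itemize}
\item For $i<j$, each of the weight spaces for $z_i\pm z_j$ has dimension $2|2$ and $\Sigma=0$.
\item The weight spaces for $z_i$ and $2z_i$ together have dimension $(t+1)|(t+1)$ and $\Sigma=(t-1)(\varepsilon_i-\delta_i)$.
\end{itemize}
So $\Sigma(\lie u)=-2\gamma(\varrho)$, and $G/P$ has even dimension $D=2k^2+k(t-1)$. The dualising sheaf of a projective supermanifold is its Berezinian \cite{OP}. Therefore
\begin{equation}\label{eq:serre}
X_a^*\cong X_{-a-2\varrho}[D].
\end{equation}
For $w\in W_0$ define
\[
\beta_w=\tfrac12\Sigma(\lie u)+\tfrac12\Sigma(w\lie u)-\Sigma(\lie u\cap w\lie u).
\]
Then $\beta_w=w\beta_{w^{-1}}$. The description of $\lie u$ above shows that $\beta_w=0$ for $w\in W$.

\begin{lem}\label{lem:beta}
Let $w\in W_0$ and let $z$ be dominant. Then $\beta_w(\hat z)\leq0$, and equality implies $w^{-1}\hat z\in\lie z$. If $\beta_w(\hat y)=0$, then $w\in W$.
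\end{lem}

\begin{proof}
A dominant $z$ is a nonnegative combination of the vectors $(1,\dots,1,0,\dots,0)$, and for $y$ all $k$ coefficients are positive. So it suffices to prove the first assertion for such a vector $z$.

Write $V^1,V^0,V^{-1}$ and $\lie g^i$ for the eigenspaces of $\hat z$. Write $V_j$, $-k\leq j\leq k$, for the eigenspaces of $w\hat y$. Put
\[
d_j=\sdim(V^1\cap V_j),\qquad d_\pm=\sum_{\pm j>0}d_j .
\]
Then $\sum_jd_j=0$ and $\sdim(V^{-1}\cap V_j)=d_{-j}$. The space $V_j$ has dimension $1|1$ for $j\neq0$, and $V_0$ has dimension $t|0$. From $\lie g^1=V^1\otimes V^0$ and $\lie g^2=\Lambda^2V^1$ we get
\begin{align*}
\sdim(\lie g^1\cap w\lie u)&=td_+-\sum_{j+j'>0}d_jd_{j'}-\sum_{j>j'}d_jd_{j'},\\
2\sdim(\lie g^2\cap w\lie u)&=\sum_{j+j'>0}d_jd_{j'}-d_+ .
\end{align*}
Adding these gives $\Sigma(\lie u\cap w\lie u)(\hat z)=(t-1)d_++\frac12\sum_jd_j^2$. Also $\Sigma(\lie u)(\hat z)=0$ and $\Sigma(w\lie u)(\hat z)=(t-1)(d_+-d_-)$. Hence
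\[
\beta_w(\hat z)=\frac{t-1}2\,d_0-\frac12\sum_jd_j^2=-\frac12\sum_{j\neq0}d_j^2 .
\]
For the last equality, note that $V^1\cap V_0$ is isotropic. So $d_0=0$ for $t\leq1$, and $d_0\in\{0,1\}$ for $t=2$.

If $\beta_w(\hat z)=0$, then all $d_j$ vanish. In this case $\hat z$ acts on each $V_j$ by a scalar and on $V_0$ by zero, which means that $\hat z\in w\lie z$.
\end{proof}

\begin{prop}\label{prop:mackey}
For $a,b\in\Lambda_t$ we have $\dim_q\Ext^*_G(X_a,X_b)=h_{b,a}$.
\end{prop}

\begin{proof}
By Frobenius reciprocity and \eqref{eq:serre},
\[
\Ext^d_G(X_a,X_b)=H^{d+D}\big(P,R\Gamma(G/P,\cL)\otimes\C_b\big),\qquad\cL=\cL_{-a-2\varrho}.
\]
We filter $R\Gamma(G/P,\cL)$ by supports along the Schubert cells, as in \cite{Kem}.

For $w\in W_0$ let $Q_w=P\cap wPw^{-1}$. The orbit $C_w=PwP/P\cong P/Q_w$ is smooth and affine, and its underlying variety is a Schubert cell. Its normal space at $wP$ is $N_w=\lie g/(\lie p+w\lie p)$, and $\Sigma(N_w)=-\Sigma(\lie u\cap w\lie u)$. The local cohomology of $\cL$ along $C_w$ is concentrated in degree $D-\dim C_w$, where $\dim$ is the even dimension. Its filtration by the annihilators of the powers of the ideal of $C_w$ is exhaustive and $P$-stable, with quotients
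\[
\Ind_{Q_w}^P\big(\cL|_{wP}\otimes\Ber N_w\otimes\Sym^jN_w\big),\qquad j\geq0.
\]
In this proof, symmetric and exterior powers are taken in the super sense. Since $P/Q_w$ is affine, the contribution of this quotient to $\Ext^d_G(X_a,X_b)$ is
\begin{equation}\label{eq:cell}
H^{d+\dim C_w}\big(Q_w,\theta_w\otimes\Sym^jN_w\big),
\end{equation}
where $\theta_w$ is the character of weight $\gamma(b+\varrho)-w\gamma(a+\varrho)+\beta_w$.

We claim that \eqref{eq:cell} vanishes for $w\notin W$. It is computed by the $H$-invariants of $\Lambda^*(\lie q_w/\lie h)^*\otimes\theta_w\otimes\Sym^jN_w$. If it is nonzero, then $\theta_w+\sigma=0$ for some sum $\sigma$ of weights of $\lie q_w^*$ and $N_w$. Such a $\sigma$ is nonpositive on both $\hat z$ and $w\hat z$ for every dominant $z$.

Let $\xi=\widehat{a+\varrho}$ and $\eta=\widehat{b+\varrho}$. Since $\lie z$ is isotropic,
\[
(\eta-w\xi,\eta+w\xi)=(\eta,\eta)-(\xi,\xi)=0 .
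\]
Evaluating $\theta_w+\sigma=0$ on $\eta+w\xi$ thus gives
\[
\beta_w(\eta)+\beta_{w^{-1}}(\xi)+\sigma(\eta+w\xi)=0 .
\]
All three terms are nonpositive, so all vanish. Lemma \ref{lem:beta} gives $w\xi\in\lie z$, and hence $(\eta-w\xi,\hat y)=0$. Evaluating on $\hat y$ now gives $\beta_w(\hat y)+\sigma(\hat y)=0$. So $\beta_w(\hat y)=0$ and $w\in W$, as claimed.

Let $w\in W$. Then $Q_w=L\ltimes(U\cap wUw^{-1})$, and $\hat y$ acts on $N_w$ with negative weights and on $\theta_w$ by zero. So only $j=0$ contributes. By \eqref{eq:HS} the contribution is a copy of $R$ generated in degree
\[
|b+\varrho-w(a+\varrho)|-\dim C_w .
\]
The first term equals $|b-wa|+(t-1)n(w)$. The description of $\lie u$ gives $\dim C_w=2\ell(w)+(t-1)n(w)$. The degree is therefore $|b-wa|-2\ell(w)$. It has the parity of $|a|+|b|$ for every $w$, so all connecting maps vanish.
\end{proof}

\subsection{Subgroups of rank one}
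For $1\leq i\leq k$ let $P_i\supset P$ be the parabolic subgroup of $G$ with the following Levi subgroup $L_i$. For $i<k$, replace the factors $i$ and $i+1$ of $L$ by $\GL(2|2)$. For $i=k$, replace the last factor $\GL(1|1)$ and $\SO(t)$ by $\SOSp(2+t|2)$ if $t\geq1$, and by $\OSp(2|2)$ if $t=0$. Put
\[
X^i_a=R\Ind_P^{P_i}\C_a,\qquad\text{so that}\qquad X_a=R\Ind_{P_i}^GX^i_a .
\]
The complex $X_a^i$ is inflated from $L_i$. It is the outer tensor product of a character with the corresponding complex for the new factor, so we may compute in that factor.

We filter line bundles by the powers of the ideal generated by the odd functions, as in \cite[Section 3]{GS}. The cohomology of the new factor with trivial coefficients is the ring of invariant polynomials on its odd part. It vanishes in odd degrees. So a complex whose cohomology is $\C$ in degrees $0$ and $2$, and zero otherwise, splits.

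\begin{lem}\label{lem:A}
Let $i<k$ and $a\in\Z^k$. Then $X^i_{s_ia}\cong X^i_a$. If $a_i=a_{i+1}$, then $\C_a$ extends to $P_i$ and $X^i_a\cong\C_a\oplus\C_a[-2]$.
\end{lem}

\begin{proof}
Let $g=a_i-a_{i+1}$. The underlying variety of $P_i/P$ is $\PP^1\times\PP^1$, and the graded pieces of $\cL_a$ are
\[
\cO(g,-g),\qquad\cO(g-1,-g-1)^{\oplus2},\qquad\cO(g-2,-g-2).
\]
If $g=0$, then $\C_a$ extends by a power of the Berezinian. After removing this twist, the cohomology is $\C$ in degrees $0$ and $2$. This gives the second statement.

Let $g\geq1$. The cohomology is a single module $N$ in degree $1$. Grade it by the eigenvalues of $\mathrm{diag}(1,1|0,0)$. It lives in three consecutive degrees, with components
\[
\Sym^{g-1}\boxtimes\Sym^{g-1},\qquad(\Sym^g\boxtimes\Sym^{g-2})\oplus(\Sym^{g-2}\boxtimes\Sym^g),\qquad\Sym^{g-1}\boxtimes\Sym^{g-1}.
\]
If $g=1$, the middle component is zero. Then the odd part of $\lie{gl}(2|2)$ acts by zero and $N$ is semisimple.

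Suppose $g\geq2$. The composition factors of $N$ have trivial central character, so their standard highest weights have the form $(p,p'|-p',-p)$. The top component of each of them is thus of the form $\Sym^n\boxtimes\Sym^n$, and it must be one of the two outer components of $N$. If it were the lowest one, the odd part would act by zero on that factor. The factor would then be one dimensional, which contradicts $g\geq2$. So $N$ is irreducible.

By Serre duality, $X^i_a[1]$ is a semisimple module for $g\leq-1$ as well. The graded pieces show that $X_a^i[1]$ and $X^i_{s_ia}[1]$ have the same character. Hence they are isomorphic.
\end{proof}

For $t=0$ we write $\det$ for the nontrivial character of $G/G^\circ$.

\begin{lem}\label{lem:C}
Let $a\in\Z^k$ with $2a_k\geq1-t$, and obtain $a'$ by replacing $a_k$ with $1-t-a_k$.
\begin{enumerate}
\item We have $X^k_{a'}\cong X^k_a[1-t]$.
\item If $a_k=0$, so that $t\geq1$, then $\C_a$ extends to $P_k$ and $X^k_a\cong\C_a\oplus\C_a[-2]$.
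\item If $t=0$ and $k=1$, then $X_0\cong X_1[1]\cong\C\oplus\det$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $k=1$, so $a$ is an integer. The underlying variety of $G/P$ is $Y\times\PP^1$, where $Y\subset\PP^{t+1}$ is the smooth quadric. For $t=0$ it consists of two points. The odd conormal bundle is $\Omega_{\PP^{t+1}}(1)|_Y\boxtimes\cO(-1)$. So the graded pieces of $\cL_a$ are
\[
\Omega^j(j+a)|_Y\boxtimes\cO(-a-j),\qquad0\leq j\leq t+1 .
\]
Their cohomology is given by Bott's formula on $\PP^{t+1}$ and the sequence
\[
0\to\Omega^j(j+a-2)\to\Omega^j(j+a)\to\Omega^j(j+a)|_Y\to0 .
\]
For $a=0$ and $t\geq1$ we get $\C$ in degree $0$ from $j=0$, and $\C$ in degree $2$ from $j=2$, and nothing else. This proves (2).

For $a\geq1$, the cohomology is a single module $N$ in degree $1$, and
\[
N|_{G_{\bar0}}=\bigoplus_jH^0\big(Y,\Omega^j(j+a)|_Y\big)\boxtimes\Sym^{a+j-2}.
\]
We show that $N$ is semisimple. For $t=0$ it is induced from $G^\circ$, so we may replace $G$ by $G^\circ$ and $Y$ by one point.

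Let $p$ and $p'$ denote the coefficients of $\delta_1$ and $\varepsilon_1$ in a weight. The even highest weights of the $j$-th summand have $p=a+j-2$ and $|p'|\in\{a-1,a\}$. For $j=t+1$ the summand is irreducible with $|p'|=a-1$. Now take the Borel subgroup in which $\delta_1$ comes first. It has $\rho=\frac t2(\varepsilon_1-\delta_1)$, so a nonzero dominant weight with trivial central character satisfies $p=|p'|+t$. This only happens for $j=t+1$. The zero weight occurs as an even highest weight with $j\leq t$ only for $a=j=1$, and then only once.

So $N$ is irreducible, unless $a=1$ and $t\geq1$. In that case it has at most two composition factors, and they are not isomorphic. Proposition \ref{prop:mackey} gives $\dim\End(N)=2$, so $N$ is semisimple. For $t=0$ and $a=1$ the $G^\circ$-module is trivial, so $X_1[1]\cong\C\oplus\det$.

In all cases $X_a[1]$ is self-dual as a complex of $G$-modules. Since $D=t+1$, formula \eqref{eq:serre} gives (1), and this also completes (3).
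\end{proof}

\begin{cor}\label{cor:dual}
For every $b\in\Z^k$, the complex $X_b$ is a shift of $X_a$ for some $a\in\Lambda_t$. For $a\in\Lambda_t$, the complex $X_a[k^2]$ is self-dual.
\end{cor}

\begin{proof}
By Lemmas \ref{lem:A} and \ref{lem:C}, up to shift $X_b$ depends only on the $W$-orbit of $b+\varrho$. Let $a\in\Lambda_t$. We pass from $a$ to $-a-2\varrho$ by permutations and $k$ applications of Lemma \ref{lem:C}(1). So \eqref{eq:serre} gives $X_a^*\cong X_a[D+k(1-t)]=X_a[2k^2]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of (1)]
Let $a\in\Lambda_t$ with $s_ia=a$. By Lemmas \ref{lem:A} and \ref{lem:C} we have $X^i_a\cong\C_a\oplus\C_a[-2]$, and likewise $X^i_0\cong\C\oplus\C[-2]$. The second isomorphism and \eqref{eq:HS} give
\[
R\cong H^*(L_i,\C)\oplus H^*(L_i,\C)[-2],
\]
where the first summand is embedded by restriction to $L$. Its image lies in $R^{s_i}$, because $s_i$ has a representative in $L_i$. By graded dimensions the image equals $R^{s_i}$.

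Consider the morphism $X^i_a\to X^i_a[-2]$ which maps the second summand identically to the first. It induces a class in $\Ext^{-2}_G(X_a,X_a)$. This class acts on $R_a=H^*(L_i,X^i_a)$ by a nonzero $R^{s_i}$-linear map of degree $-2$. Since $R$ is free over $R^{s_i}$ with generators in degrees $0$ and $2$, this map is a nonzero multiple of $\partial_i$.

Now let $t=0$ and $a_k=1$. By Lemma \ref{lem:C}(3) for $X_0$, we have $H^*(\SOSp(2|2),\C)=\C[x_k]$. The second component of $\OSp(2|2)$ acts by $x_k\mapsto-x_k$. Hence the cohomology of $\OSp(2|2)$ is $\C[x_k^2]$ with coefficients in $\C$, and $x_k\C[x_k^2]$ with coefficients in $\det$. The involution $(1,-1)$ of $X_1[1]\cong\C\oplus\det$ therefore induces an endomorphism of $X_a$ which acts on $R_a$ as $s_k$.

Together with Section \ref{sec:poly}, this shows that the image of $\Phi$ contains all $R\tau_w$, where for $t=0$ we use the second choice in Lemma \ref{lem:tau}. By Proposition \ref{prop:basis} the image contains $\T_{b,a}$. By Proposition \ref{prop:mackey} the source of $\Phi$ has the same graded dimension as $\T_{b,a}$. So $\Phi$ is an isomorphism onto $\T_{b,a}$.
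\end{proof}

\begin{proof}[Proof of (2)]
By (1) and Proposition \ref{prop:basis}, the objects $X_a[k^2]$ and $\cK_a$ have the same graded algebra of morphisms. Idempotents split on both sides, so we can transport Proposition \ref{prop:dec}. We obtain complexes $S(c)\in D^b(\cB_t)$ with
\[
X_a[k^2]\cong\bigoplus_cS(c)\otimes M_{a,c}.
\]
Every $c\in\cP$ occurs; for $t=0$ this follows from Lemma \ref{lem:morita}. Since the $\IC_c$ are irreducible perverse sheaves,
\begin{equation}\label{eq:pos}
\Ext^{<0}(S(c),S(c'))=0,\qquad\Hom(S(c),S(c'))=\begin{cases}\C&\text{if }c=c',\\0&\text{otherwise.}\end{cases}
\end{equation}

We show that $S(c)$ is an irreducible module. Choose $a\in\Lambda_t$ with $M_{a,c}\neq0$. By Corollary \ref{cor:dual} and the Krull--Schmidt property, $S(c)^*\cong S(c')[n]$ for some $c'$ and $n$, and $M_{a,c'}\cong M_{a,c}^*[n]$. Both multiplicity spaces are symmetric, so $n=0$.

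Let $d$ be maximal with $H^d(S(c))\neq0$, and let $N$ be an irreducible quotient of this module. Then $N\cong N^*$ embeds in $H^{-d}(S(c'))$, which is the lowest cohomology of $S(c')$. The composite
\[
S(c)\longrightarrow N[-d]\longrightarrow S(c')[-2d]
\]
is nonzero on $H^d$. So $d\leq0$ by \eqref{eq:pos}. The same argument applies to $S(c')\cong S(c)^*$, and hence $S(c)$ is concentrated in degree $0$. By \eqref{eq:pos} the composite is now an isomorphism. It factors through $N$, so $S(c)\cong N$.

It remains to see that every irreducible $N\in\cB_t$ is one of the $S(c)$. By Corollary \ref{cor:dual} it suffices to find $N$ as a composition factor in the cohomology of some $X_b$. For $t=0$ we have $X_b\otimes\det\cong X_b$, so we may work with $G^\circ$.

By \cite[Proposition 1]{GS}, the duals of the Euler characteristics of the line bundles on $G^\circ/B$ have the characters
\[
\mathcal E(\lambda)=\frac{D_1}{D_0}\sum_w\operatorname{sgn}(w)\,e^{w(\lambda+\rho)} .
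\]
Here $w$ runs through the Weyl group of $\lie g_{\bar0}$, and $D_0$ and $D_1$ are the even and odd Weyl denominators. The module $N$ is a quotient of $U(\lie g)\otimes_{U(\lie g_{\bar0})}N$, whose character is $D_1^2\operatorname{ch}N$. By Weyl's character formula this is a linear combination of the $\mathcal E(\lambda)$. So $N$ occurs in some $\mathcal E(\lambda)$, and this $\lambda$ has trivial central character. Conjugating $\lambda+\rho$ changes $\mathcal E(\lambda)$ only by a sign, so we may assume $\lambda\in\gamma(\Z^k)$. The quotient $P/B$ is purely odd, and all composition factors of $\Ind_B^P(-\lambda)$ are of the form $\C_b$. By induction in stages, $N\cong N^*$ occurs in the cohomology of some $X_b$.
\end{proof}

\section{Applications}

\subsection{Arbitrary blocks}\label{sec:all}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Part (1) follows from Theorem \ref{thm:main}, Lemma \ref{lem:morita} and \cite[Theorem 2]{GS}.

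For (2) let $t=0$. By Clifford theory, the restrictions of the $X_a$ to $G^\circ$ are sums of shifted irreducibles, and every irreducible in the principal block of $G^\circ$ occurs. We have
\[
\Ext^*_{G^\circ}(X_a,X_b)=\Ext^*_G(X_a,X_b)\oplus\Ext^*_G(X_a,X_b\otimes\det).
\]
Since $X_a$ is induced from $G^\circ$, there is a canonical isomorphism $X_a\otimes\det\cong X_a$. So tensoring with $\det$ defines an involution of $\T^+$, and the spaces above form the skew group algebra $\T^+\rtimes\Z/2$.

By Proposition \ref{prop:basis}, the algebra $\T^+$ is generated by the $1_a$, $x_i$, $u_i^\pm$, the $\partial_i$ with $i<k$, and $s_k$. All generators except $s_k$ are induced from subgroups of $G^\circ$, so the involution fixes them. It exchanges the two summands of $\C\oplus\det$, so it sends $s_k$ to $-s_k$.
\end{proof}

\subsection{Dimensions of extension groups}
Consider the free $\Z[q+q^{-1}]$-module with basis $\mathbf x_c$, $c\in\cP$. Equip it with the bilinear form
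\[
\langle\mathbf x_c,\mathbf x_{c'}\rangle=\frac{h_{c',c}}{f_cf_{c'}}\in\Z(\!(q)\!).
\]

\begin{cor}\label{cor:dim}
There are unique elements $\mathbf s_c\in\mathbf x_c+\sum_{c'\subsetneq c}\Z[q+q^{-1}]\,\mathbf x_{c'}$ such that $\langle\mathbf s_c,\mathbf s_{c'}\rangle\in q\Z[\![q]\!]$ whenever $c'\subsetneq c$. For all $c,c'\in\cP$ they satisfy
\[
\dim_q\Ext^*_G(S(c),S(c'))=\langle\mathbf s_c,\mathbf s_{c'}\rangle .
\]
\end{cor}

\begin{proof}
By Proposition \ref{prop:dec}, the equations $\mathbf x_c=\sum_{c'}f_c^{-1}\dim_q(M_{c,c'})\,\mathbf s_{c'}$ are unitriangular over $\Z[q+q^{-1}]$. They define elements $\mathbf s_c$ with $\langle\mathbf s_c,\mathbf s_{c'}\rangle=\dim_q\Ext^*(\IC_c,\IC_{c'})$. By Theorem \ref{thm:main} these have the stated properties.

For uniqueness, argue by induction on $c$. Another solution differs from $\mathbf s_c$ by a sum $\sum_{c'\subsetneq c}p_{c'}\mathbf s_{c'}$. Suppose this is nonzero. Let $q^{-n}$ be the lowest power occurring in any $p_{c'}$, so that $n\geq0$. Pairing with the corresponding $\mathbf s_{c'}$ gives a nonzero coefficient of $q^{-n}$, a contradiction.
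\end{proof}

The proof also gives the recursion. Starting from $\mathbf x_c$, one removes the nonpositive powers of $q$ from the pairings with the smaller $\mathbf s_{c'}$, lowest power first.

\begin{ex}
If $|a-wa|>2\ell(w)$ for all $w\neq1$, then $X_a[k^2]$ is irreducible. For two such weights, \eqref{eq:h} is already the Poincar\'e series of the extension groups.

At the other extreme, $S(\emptyset)$ is the trivial representation. For $k=2$ and $c=(1)$, $(2)$, $(2,1)$, the series $\dim_qH^*(G,S(c))$ is $(1-q^4)^{-1}(1-q^8)^{-1}$ times $q^4$, $q^3+q^5$ and $q+q^7$ respectively.
\end{ex}

\subsection{Koszul duality}
Here we use the description of blocks by circle diagrams. It is stated in \cite[Theorem B and Corollary C]{ES17} and proved in \cite{ES21}. We need the following consequences for the basic algebra $A$ of a block of $\OSp(r|2n)$ of atypicality $k$.
\begin{itemize}
\item The algebra $A$ is graded in degrees $0,\dots,2k$, and $A_0$ is spanned by the primitive idempotents.
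\item Reflecting diagrams is a graded anti-involution which fixes these idempotents.
\item Every indecomposable projective module has Loewy length $2k+1$, see \cite[Introduction]{ES17}.
\end{itemize}
The first and last properties imply that $A_1e\neq0$ for each of these idempotents $e$.

\begin{proof}[Proof of Theorem \ref{thm:koszul}]
We first identify $\cB$ with $\cB_t$. For $t=0$ there is nothing to do. For $t=1$ we have $\OSp(2k+1|2k)=G\times\Z/2$. For $t=2$, a reflection in $\mathrm O(2)$ normalises $P$ and centralises $\GL(1|1)^k$. So the $X_a$ extend to $\OSp(2k+2|2k)$, and the reflection acts trivially on $\V(X_a)$. Since $\Phi$ is injective, it acts trivially on $\Ext^*_G(X_a,X_b)$. Thus the $S(c)$ extend with unchanged extension groups, and they have no extensions with their twists by the sign character. Hence restriction is an equivalence $\cB\to\cB_2$.

The grading of $A$ gives $E=E(\cB)$ a second grading, which we call the weight. The weights on $\Ext^d$ are at least $d$. Koszulity means that they are all equal to $d$. Let $I$ be the span of the bihomogeneous elements whose weight exceeds their degree. This is an ideal, and we must show that $I=0$.

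Choose $a\in\Lambda$ with $a_k$ and all $a_i-a_{i+1}$ at least $2k^2+4$. For $b\in\Lambda$ and $w\neq1$ we have $|b-wa|-2\ell(w)\geq4$. For $a\pm e_i$ in place of $a$, the bound is $3$. So $S=X_a[k^2]$ and $S_{\pm i}=X_{a\pm e_i}[k^2]$ are irreducible.

Suppose that $S'$ is irreducible with $\Ext^1(S,S')\neq0$. By symmetry of the multiplicities, $S'[n]$ is a summand of some $X_b[k^2]$ with $n\geq0$. Then $\T_{b,a}$ is nonzero in degree $1-n$, which forces $|b-a|\leq1$. Since $\Ext^1(S,S)=0$, the module $S'$ is one of the $S_{\pm i}$.

The spaces $\Ext^1(S,S_{\pm i})$ and $\Ext^1(S_{\pm i},S)$ are one dimensional, and their product is spanned by $x_i\in\Ext^2(S,S)$. So every $x_i$ is homogeneous for the weight. Because $A_1e\neq0$, one of the spaces $\Ext^1(S,S_{\pm i})$ has weight $1$. By the anti-involution, so has the space in the opposite direction. Hence some $x_i$ has weight $2$.

By Lemma \ref{lem:tau} we have $\T_{b,b'}\otimes_{R^W}K^W=\End_{K^W}(K)$ for all $b$ and $b'$. This has two consequences. First, the centre of $\Ext^*(S,S)=\T_{a,a}$ is $R^W$. Its degree $4$ part is spanned by $x_1^2+\dots+x_k^2$, so this element is homogeneous for the weight. Therefore all $x_i$ have weight $2$, and $I\cap R1_S=0$. Second, $E$ is torsion free over $R^W$ and $E\otimes_{R^W}K^W$ is a simple algebra. So every nonzero ideal of $E$ contains a nonzero element of $R^W1_S$. It follows that $I=0$, and $A$ is Koszul.

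A Koszul algebra is recovered from its Yoneda algebra by quadratic duality \cite{BGS,MOS}. By Theorem \ref{thm:main} the algebra $E$ does not depend on $t$, so neither does $A$. Finally, the dg algebra which computes $E$ carries the weight grading, and its cohomology lies on the diagonal. It is therefore formal. So $D^b(\cB)$ is equivalent to the category of perfect dg modules over $E$, and by graded Morita equivalence to that over $\T$.
\end{proof}

\end{document}
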